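# Poisson Gap Statistics for Random Quadratic Polynomials Modulo One

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the phases $\alpha n^2+\beta n \bmod 1$, $1\le n\le N$, of a quadratic Weyl sum, where $(\alpha,\beta)$ has an absolutely continuous distribution. Their normalised gaps are conjectured to be exponentially distributed. So far this was known, along subsequences, only for a null set of very well approximable $\alpha$. We prove it in probability along a sequence of lengths $N_j$ with $\log N_{j+1}\sim\log N_j$, and hence along a subsequence for almost every $(\alpha,\beta)$. We deduce the same law for the one-parameter phases $(\frac12n^2+cn)x+\alpha n$ on most blocks of length $X^{2/3-o(1)}$ in $[X,2X]$. High moments of the counting function are not Poissonian, so the proof cannot proceed by moments. It uses averaging modulo a prime slightly larger than $\log N$ and an entropy argument.

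**Contents.** 1. Introduction. 2. Preliminaries. 3. Averaging modulo a prime. 4. A covering lemma. 5. Propagation of matchings. 6. Infinitesimal symmetries. 7. Proof of the main theorems. A. Two fourth moment bounds.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and let $P(n)=\alpha n^2+\beta n+\gamma$ have random coefficients. The normalised Weyl sum $N^{-1/2}\sum_{n\le N}e(P(n))$ has a non-Gaussian limit law [3, 9], whose heavy tails were estimated precisely by Cellarosi, Griffin and Osman [2]. This sum is one Fourier coefficient of the point set $P(1),\dots,P(N)\bmod 1$. The main conjecture about these points is that, on the scale $1/N$, they nevertheless behave like independent uniform points. It goes back to Berry and Tabor [1] and to Rudnick and Sarnak [14].

Let $F_N(s;P)$ be the proportion of the $N$ gaps between neighbouring points that exceed $s/N$, and put
$$\mathcal D_N(P)=\sup_{s\ge0}|F_N(s;P)-e^{-s}|.$$
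The conjecture is that $\mathcal D_N(P)\to0$ for typical $P$. The following is known.

* *Moments.* The pair correlation is almost surely Poissonian [14]; see also [10, 19]. For random coefficients the first four moments of the counting function are Poissonian [12], but high moments are not [16].
* *Special coefficients.* Rudnick, Sarnak and Zaharescu [15] proved that $\mathcal D_N(\alpha n^2)\to0$ along a subsequence for certain very well approximable $\alpha$; see also [18]. These $\alpha$ form a null set.
* *Large degree.* For almost all $\alpha$, the $k$-point correlation of $\alpha n^d$ is Poissonian when $d>(2k)^{4k}$ [7]. This does not determine the gap distribution in any fixed degree.

We prove the exponential law for typical quadratic polynomials along a sequence of lengths.

**Theorem 1.1.** *There are integers $N_1<N_2<\cdots$ with $\log N_{j+1}/\log N_j\to1$ such that*
$$\mathcal D_{N_j}(\alpha n^2+\beta n)\to0$$
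*in probability, for every absolutely continuous law of $(\alpha,\beta)$. Along a fixed subsequence of $(N_j)$, the convergence holds for Lebesgue almost every $(\alpha,\beta)$.*

In particular, for almost every $(\alpha,\beta)$ no limiting gap distribution other than the exponential one can exist. The next theorem concerns the phases studied in [2], in which only one parameter is random. It includes the sequence $n^2x$.

**Theorem 1.2.** *There are integers $N(X)=X^{2/3-o(1)}$ with the following property. Fix $c,\alpha\in\mathbb R$, let $x$ have an absolutely continuous law, and set $P(n)=(\frac12n^2+cn)x+\alpha n$. If $M$ is an independent uniform integer in $[X,2X]$, then $\mathcal D_{N(X)}(P(M+\cdot))\to0$ in probability as $X\to\infty$.*

Both results follow from a statement about a planar point process. For real $N\geq1$ and $v=(n,m)\in\mathbb Q^2$ put
$$z_P(v)=\big(n/N,\;N(P(n)-m)\big),\qquad \Pi_N=\{z_P(v):v\in\mathbb Z^2\},$$
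where $(\alpha,\beta,\gamma)$ is uniform in $[0,1]^3$. Points of the plane are written $z=(t,y)$. Our main result is the following.

**Theorem 1.3.** *Let $\mathcal U$ be an open neighbourhood of the law of the Poisson process of intensity one on $\mathbb R^2$. There is $\eta_0>0$ such that, for every $0<\vartheta<\frac12$ and all large $N_*$,*
$$\int_{N_*^{1-\vartheta}}^{N_*}\mathbf 1\big[\operatorname{law}(\Pi_N)\in\mathcal U\big]\,\frac{dN}N\ \ge\ \eta_0\,\vartheta\log N_* .$$

**Remark 1.4.** These results fall short of the full conjecture. We do not obtain convergence along all $N$, and we do not treat $\alpha n^2$ on the initial segment $[1,N]$. The proof gives no rate.

The argument runs as follows. If $\Pi_N$ is far from Poisson, the presence of one point biases the others. We average this bias over the polynomials $P-Q/p$, where $Q$ has integer coefficients and $p$ is a prime slightly larger than $\log N$. The average then detects individual points (Section 3). All these averages can be described by $o(\log N)$ bits (Section 4). They also force two configurations that are close in one region to remain close in larger ones (Section 5). The displacement between such configurations is an infinitesimal symmetry of the limit law, and we classify these symmetries (Section 6). It follows that each shortening of $N$ destroys a definite amount of information. Since only $o(\log N)$ bits are available, almost all lengths in $[N^{1-\vartheta},N]$ cannot be far from Poisson (Section 7).

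Several ideas come from elsewhere. Lemma 2.1 is a variant of Watanabe's characterisation of the Poisson process [17]. Shear-invariant point processes were studied by Davidson and Kallenberg, and Kallenberg's lattice example [5] shows that linear shears do not suffice. The sampling in Section 4 follows Katz and Trevisan [6], and its extrapolation step is akin to [11]. The comparison of nearby configurations is modelled on Ratner [13], and the entropy balance on arguments such as [8]. Lemma A.1 is a 3-adic version of the overlap argument for the cone in [4].

## 2. Preliminaries

From now on $P$ is a real polynomial of degree at most 2. Every function of $P$ below has an integer period in the coefficients, and $\mathbb E,\mathbb P$ refer to the uniform law over a period. The values of $P$ at three distinct rationals are independent and uniform modulo any integer.

### 2.1 Test functions and conditional means

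A *lattice* means a group $a\mathbb Z\times b\mathbb Z$ with $a,b\in\mathbb Q_{>0}$. A *test function* is a function $f:\mathbb R^2\times\mathbb Q^2\to[0,1)$ that is smooth and compactly supported in the first variable. In the second variable it must be supported on a lattice and periodic under a lattice. It is *plain* if $f(z,v)=f(z)\mathbf 1_{\mathbb Z^2}(v)$. Put
$$\Phi_f(P)=\prod_{v\in\mathbb Q^2}\big(1-f(z_P(v),v)\big).$$
For $n\in\mathbb Q$ and $x\in\mathbb R$, let $G_f(n,x)$ be the mean of $\Phi_f$ over the plane $\{P:P(n)=x\}$. Let $g_f=G_f-\mathbb E\Phi_f$. Pairwise independence gives Bessel's inequality
$$\sum_{n\in\mathbb Q}\mathbb E\,g_f(n,P(n))^2\le1.\tag{2.1}$$

Three kinds of substitution preserve the law of $P$.

* The map $P\mapsto bP(a\,\cdot)$, with $a,b\in\mathbb Q^\times$, *rescales* both variables of a test function. Reflections are included.
* Adding $N^{-1}X(\cdot/N)$, with $\deg X\le2$, *shears* positions by $(t,y)\mapsto(t,y+X(t))$.
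* Translation gives, for $v_0=(n_0,m_0)$ and $z_0=(n_0/N,y_0)$,
$$G_{f(\cdot-z_0,\,\cdot-v_0)}(n_0+n,\ m_0+y_0/N+x)=G_f(n,x).\tag{2.2}$$
We call $f(\cdot-z_0,\cdot-v_0)$ the function $f$ *centred* at $(z_0,v_0)$.

Given $P(n)$, the expected numbers of points and of pairs of points in a compact set are bounded. Therefore translating or shearing $f$ by an amount $\tau$ changes $G_f$ by $O_f(\tau)$, uniformly in $n,x,N$. For plain $f$, the function $\Gamma_f(z)=G_{f(\cdot+z)}(0,0)$ has uniformly bounded first and second derivatives. By (2.2), $\Gamma_f(n/N,y)=G_f(n,y/N)$ for $n\in\mathbb Z$.

### 2.2 Consequences of a non-Poisson limit

Fix $\mathcal U$, and call $N$ *bad* if $\operatorname{law}(\Pi_N)\notin\mathcal U$. Take limits along an ultrafilter of bad lengths tending to infinity. The limit law $\mu$ of $\Pi_N$ is not Poisson. It is invariant under translations, reflections and shears. Its intensity is Lebesgue measure, and its pair correlation is at most Lebesgue measure.

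**Lemma 2.1.**

*(i) There are plain $f_1,f_2$, supported in $t<0$, such that the Jacobian matrix of $(\Gamma_{f_1},\Gamma_{f_2})$ at $0$ has an invertible limit. There is also a plain $f_0$, supported in $t<0$, with $\lim g_{f_0}(0,0)\ne0$.*

*(ii) Let $K\subset K'$ be lattices of prime index. There is a $K$-periodic test function $f$, vanishing near $t=0$ and $K'$-periodic on $t>0$, such that $v\mapsto\lim G_f(v)$ is not constant on $K'/K$.*

*Proof.* Given test functions $f,\bar f$, let $f_\tau$ equal $f$ on $t<\tau$ and $\bar f$ on $t\ge\tau$. Put $L(\tau)=\lim\mathbb E\Phi_{f_\tau}$. Obtain $F$ from $f_\tau$ by a smooth cut-off that vanishes near the strip $\tau\le t\le\tau+\Delta$ and equals 1 at distance $\Delta$ from it. The expected number of relevant pairs of points in the enlarged strip is $O(\Delta^2)$. Hence
$$L(\tau+\Delta)-L(\tau)=-\lim\mathbb E\!\!\sum_{\tau\le n/N<\tau+\Delta}\!\!(f-\bar f)(z_P(v),v)\,G_F(n,P(n))+O(\Delta^2),\tag{2.3}$$
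where the sum is over $v=(n,m)$.

(i) Suppose there is no $f_0$, and take $f$ plain and $\bar f=0$. By (2.2) and equicontinuity we may replace $G_F$ by $\mathbb E\Phi_F$ in (2.3). Then $L'(\tau)=-L(\tau)\int f(\tau,y)\,dy$. So $\lim\mathbb E\Phi_f=e^{-\int f}$ and $\mu$ is Poisson, which is false.

The function $\lim(\Gamma_{f_0}-\mathbb E\Phi_{f_0})$ is nonzero at $0$. It tends to zero at infinity, being Lipschitz and square integrable by (2.1). So it is not constant on any ray from $0$, and its gradients in the half-plane $t\ge0$ span $\mathbb R^2$. Two translates of $f_0$ serve as $f_1,f_2$.

(ii) Suppose there is no such function. Let $\bar f$ be the average of a $K$-periodic $f$ over $K'/K$. The limit on the right of (2.3) vanishes, so $\lim\mathbb E\Phi_f=\lim\mathbb E\Phi_{\bar f}$.

Let $r$ be the index, and write $K'=\sigma K$, where $\sigma$ divides one coordinate by $r$. By rescaling, the same identity holds for each pair $\sigma^jK\subset\sigma^{j+1}K$. Thus $\lim\mathbb E\Phi_f$ takes the same value for all the functions $f=r^{-j}\phi(z)\mathbf 1_{\sigma^jK}(v)$. The sum of such an $f$ over all points has constant mean and variance $O(r^{-j})$. Letting $j\to\infty$ shows that the points indexed by $K$ are Poisson in the limit. They form a rescaled copy of $\Pi_N$, a contradiction. ∎

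The next lemma recovers the position of a point from its conditional means.

**Lemma 2.2.** *Let $f$ be plain and $\kappa>0$. There is an integer $r$ such that for every $\theta>0$ there is $k_0$ with the following property. Suppose that $N$ is large and that*
$$|g_f(n,k(x+bn/N^2))|\ge\kappa\qquad(1\le k\le k_0,\ b=0,1).$$
*Then there is $m$ with $(n,m)\in r^{-1}\mathbb Z^2$ and $|n/N|+N|x-m|\le\theta$.*

*Proof.* If $|g_f(n,x)|\ge\kappa/2$, then $|g_f(n',x')|\ge\kappa/4$ whenever $n'\in n+\mathbb Z$ and $|n'-n|/N+N|x'-x|$ is below a fixed constant. By (2.1), for each $n$ the set $\{x\bmod1:|g_f(n,x)|\ge\kappa/2\}$ is covered by $B=O(1)$ arcs of length $1/N$.

This set is invariant under translation by $n$, so $n$ has bounded denominator. By the Lipschitz bound for shears it contains an interval of length $\gg|n|/N^2$, so $n=O(N)$.

Put $x_b=x+bn/N^2$. Two of its first $B+1$ multiples lie in one arc, so $\|k'x_b\|\le1/N$ for some $1\leq k'\le B$. The first $\lfloor k_0/B\rfloor$ multiples of $k'x_b$ also lie in the arcs, which forces $\|k'x_b\|\ll1/(k_0N)$. Take $r$ divisible by $B!$ and by the possible denominators of $n$. The case $b=0$ gives $m$, and the difference of the two cases gives $|n|\ll N/k_0$. ∎

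## 3. Averaging modulo a prime

Let $\sqrt{N_*}\le N\le N_*$, and let $p$ be a uniformly random prime in $[p_*,2p_*]$, where
$$p_*=\omega^{-1}\log N_*,\qquad \omega^{-1}=\log\log N_*\,(\log\log\log N_*)^2 .$$
Expectations now include $p$. A nonzero integer of size $N^{O(1)}$ is divisible by $p$ with probability $O(\omega)$.

Fix an integer $q$. A *site* $i=(n,m)\in\mathbb Z^2$ of $P$ has three attributes:

* its *position* $z_i=(n/N,\,N(P(n)-m/p))$;
* its *label* $c_i=(n,m)\bmod p$;
* its *colour* $(n,m/p)\bmod q$.

Identify a polynomial $Q$ over $\mathbb F_p$ of degree at most 2 with its graph in $\mathbb F_p^2$. Lift it to a polynomial with coefficients in $q\mathbb Z$, and put $P_Q=P-Q/p$. The points $z_{P_Q}(v)$, $v\in\mathbb Z^2$, are exactly the positions of the sites with label on $Q$, and $v\bmod q$ is the colour.

Let $f$ be supported on $\mathbb Z^2$ and $q\mathbb Z^2$-periodic, so that it can be evaluated at sites. Put $a(c)=1-\prod_{c_i=c}(1-f(i))$. The *vote* for the label $c$ is
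$$U_f(c)=\operatorname*{avg}_{Q\ni c}\ \prod_{c'\in Q\setminus\{c\}}(1-a(c')).\tag{3.1}$$
We also write $V_f(c)=(1-a(c))U_f(c)=\operatorname{avg}_{Q\ni c}\Phi_f(P_Q)$. Represent each label as $c=(n_c,m_c)$ with $m_c\in q\mathbb Z$.

**Lemma 3.1.** *Fix $q$, a square $A$, a tolerance $\kappa>0$ and finitely many test functions as above. Let $\mathcal F$ be the family of their centred versions supported in $A$. There is a function $\mathcal E=\mathcal E(P)\ge0$, also depending on $p$, with $\mathbb E\,\mathcal E=O(\omega)$ and the following properties.*

*(a) The number of sites of each colour in each square of a fixed unit grid on $A$ is $p(q^{-2}+O(\sqrt{\mathcal E}))$. At most $\mathcal Ep$ pairs of sites in $A$ share a label.*

*(b) If $\mathcal E<1$, then $|\operatorname{avg}_Q\Phi_f(P_Q)-\mathbb E\Phi_f|\le\kappa$ for all $f\in\mathcal F$, and all but $\mathcal Ep$ labels are regular.*

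*Here $c$ is* regular *if there is a rational $n\equiv n_c\pmod p$ with*
$$|V_f(c)-G_f(n,P(n)-m_c/p)|\le\kappa\qquad\text{for all }f\in\mathcal F,$$
*and if at most one site in $A$ has label $c$, its first coordinate being this $n$.*

*Proof.* Part (a) follows from pairwise independence. For (b), it suffices to treat finitely many $f$, since all quantities are Lipschitz in the centre. Each $\Phi_f$ has Lipschitz constant $N^{O(1)}$. We may therefore replace it by a Fejér mean $\sum_k\hat\Phi(k)e(k\cdot P/q)$ of degree $N^{O(1)}$, where $k=(k_0,k_1,k_2)$ is paired with the coefficients of $P$.

*Fourier expansion.* The average over all $Q$ retains the frequencies $k\equiv0\pmod p$. It differs from $\mathbb E\Phi_f$ by $O(\omega)$ in mean square. The average over $Q\ni c$ retains the frequencies $k\equiv k_0(1,n_c,n_c^2)$. Compare it with
$$S(c)=\sum_{n\equiv n_c}g_n,\qquad g_n=g_f(n,P(n)-m_c/p).$$
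This sum consists of the same Fourier terms, restricted to nonzero $k=k_0(1,n,n^2)$. A frequency in $V_f(c)-\operatorname{avg}_Q\Phi_f(P_Q)-S(c)$ thus has $p\mid k_1^2-k_0k_2\ne0$ or $p\mid k\neq 0$. Each such frequency occurs for at most $p$ labels. The expected sum over $c$ of the squared differences is therefore $O(\omega p)$.

*Variances.* Put $\sigma(n_c)=\sum_{n\equiv n_c}\mathbb Eg_n^2$. Translating $f$ horizontally by $j/N$, with $q\mid j$ and $|j|\le pq$, shifts $n_c$ by $j$ and changes $\Phi_f$ by $O(p/N)$ in $L^2$. By Bessel's inequality the numbers $\sqrt{\sigma(n_c)}$ agree up to $O(p/N)$. Hence $\sigma(n_c)=O(1/p)$.

It remains to show that a single term dominates $S(c)$, outside probability $O(\omega/p)$. Put $\tau=p^{-3/5}$.

*Small terms.* Truncate each $g_n$ to $[-\tau,\tau]$. The means of the truncations total $O(1/(p\tau))=o(1)$ in absolute value. Subtract these means and take Fejér means of degree $N^{O(1)}$ again. By Lemma A.1, the sum has fourth moment $O(p^{-2}\log N)=O(\omega/p)$.

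*Large terms.* Let $x_n$ be the maximum of $|g_n|$ over our functions if this exceeds $\tau$, and $0$ otherwise. Set $x_n=2$ instead if $n$ gives a site in $A$ with label $c$. Then $\sum\mathbb Ex_n^2\ll p^{-1}$ and $\sum\mathbb Ex_n\ll p^{-2/5}$. Fix $\kappa'>0$. By pairwise independence, two of the $x_n$ exceed $\kappa'$ with probability $O(p^{-2})$. If the sum without the two largest terms exceeds $\kappa'$, then $\sum x_nx_{n'}x_{n''}\ge\kappa'^3$, summed over distinct triples. By independence of triples this has probability $O(p^{-6/5})$.

Both probabilities are $O(\omega/p)$. Choose $n$ to maximise $x_n$. ∎

## 4. A covering lemma

The votes can be described with far fewer bits than the configuration. Write $U_a$ for the right side of (3.1).

**Lemma 4.1.** *Given $C\geq1$ and $\kappa>0$, there is $\kappa_1>0$ such that the following holds for large $p$. The functions $a:\mathbb F_p^2\to[0,1]$ with at most $Cp$ nonzero values fall into at most $\exp(p(\log p)^{-1-\kappa_1})$ classes. Any two functions in one class satisfy $|U_a-U_{a'}|\le\kappa$ outside $\kappa p$ labels.*

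*Proof.* Round $a$ down to a multiple of $\kappa/10C$. Let $S$ be its support, let $\ell=\log p$, and fix a large integer $k$. For a function $\psi(Q)$, let $\langle\psi\rangle$ be its average. Let $\langle\psi\rangle_c$ be its average over $Q\ni c$, computed after deleting $c$ from $S$ and its subsets. Independence of the values of $Q$ at two points gives
$$\sum_{c\notin S}|\langle\psi\rangle_c-\langle\psi\rangle|^2\le p\langle\psi^2\rangle.\tag{4.1}$$

*Sampling.* Keep each element of a set $S'\subset S$ independently with probability $\theta$, recording boundedly many bits about it. If $S'$ lies in a known set of size $Mp$, this sample costs $O(\theta p\log(M/\theta))$ bits.

Call $\psi$ *estimable* if $\psi(Q)$ is the expectation of a function of $Q$ and the sample on $Q$ that is bounded by $p^{o(1)}$. One sampling decision changes the estimate of $\langle\psi\rangle_c$ by $p^{-1+o(1)}$. By the bounded differences inequality, some sample therefore determines every $\langle\psi\rangle_c$ to within $o(1)$. Products of boundedly many estimable functions are estimable from independent samples.

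We need functions of the form
$$(1-\sigma)^{|Q\cap S'|}\sum_{I\subset Q\cap S',\ |I|\le2k}b_I,\tag{4.2}$$
where $b_I$ is bounded and determined by the data of $I$. There are three estimators.

1. If $\sigma=\theta=\ell^{-3}$, use $b_I((1-\theta)/\theta)^{|I|}$ when the sample on $Q$ is exactly $I$. The cost is $O(p\ell^{-2})$.

2. Let $\sigma=\ell^{-1/(40k)}$ and $\theta=\sigma^{1/2}/\ell$. Suppose that $S'$ lies in a known set $K$ of size $p\ell^{O(1)}$, and restrict to $|Q\cap K|\le\ell^{O(1)}$. Put $\lambda=\sigma^{-1/4}$. For an integer $x\geq0$, integrate
$$(1-1/\zeta)^x\,\frac{e^{\lambda(\sigma\zeta-1)}}{\zeta(\sigma\zeta-1)}$$
around the strip $1/(2\sigma)\le\operatorname{Re}\zeta\le1/(2\theta)$. This gives
$$(1-\sigma)^x=\int(1-s)^x\,d\nu(s)+O(e^{-\lambda/2}).$$
Here $\nu$ is a complex measure on the circle $|s-\theta|=\theta$, of norm $O(e^{\lambda\sigma/\theta})=p^{o(1)}$. The error is smaller than every power of $1/\ell$ and can be ignored. If $y$ labels on $Q$ are sampled, use the sum of $b_I((1-\sigma)/\theta)^{|I|}\int(1-s/\theta)^{y-|I|}d\nu$ over sampled sets $I$. The cost is $O(p\ell^{-1-1/(80k)}\log\ell)$.

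3. If $S'\subset K$ and we restrict to $|Q\cap K|\le\sqrt\ell$, then $\prod_{Q\cap S'}(1-a)$ is estimable with $\theta=\ell^{-3}$. Use the product of $1-a/\theta$ over the sample.

*Removing labels with large moments.* Given $S'$, $\sigma$ and a known cut-off $\chi(Q)\in\{0,1\}$, put $S_1=S'$ and $B_j=(2C)^j/j!$. Define successively
$$\psi_j=\chi\,(1-\sigma)^{|Q\cap S'|}\binom{|Q\cap S_j|}{j}.$$
Mark every label whose estimate of $\langle\psi_j\rangle_c$ exceeds $\frac32B_j$. Obtain $S_{j+1}$ by removing the marked labels from $S_j$.

We have $\langle\psi_1\rangle\le B_1$ and $\langle\psi_{j+1}\rangle\le2CB_j/(j+1)=B_{j+1}$. Since $\psi_j\le\sigma^{-j}$, (4.1) shows that $O(p\sigma^{-4k})$ labels are marked in $2k$ rounds. With the weight $\chi(1-\sigma)^{|Q\cap S'|}$, the number of unmarked labels of $S'$ on $Q$ has $2k$-th moment at most that of a Poisson variable $Y$ of mean $2C$.

Apply this procedure to $S$, with estimator 1 and $\chi=1$. The marked set $K_1$ has size at most $p\ell^{13k}$. Apply it again to $S\cap K_1$, with estimator 2 and $\chi_1=\mathbf 1[|Q\cap K_1|\le\ell^{14k}]$. The new marked set $K_2$ has size $O(p\ell^{1/10})$. Put $\chi_2=\mathbf 1[|Q\cap K_2|\le\sqrt\ell]$, $S^+=S\cap K_1\cap K_2$ and $S^-=S\setminus S^+$.

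*Approximating the product.* With $\sigma$ as in estimator 2, let
$$W=\chi_1\chi_2(1-\ell^{-3})^{|Q\cap S|}(1-\sigma)^{|Q\cap S\cap K_1|},\qquad
\Psi=W\prod_{Q\cap S^+}(1-a)\sum_{I\subset Q\cap S^-,\,|I|<k}\ \prod_I(-a).$$
Then $\Psi$ is a bounded sum of products of the three estimable types, and $\langle1-W\rangle=o(1)$. By the Bonferroni inequalities,
$$\Big|\Psi-\prod_Q(1-a)\Big|\le E:=1-W+W\binom{|Q\cap S^-|}k .$$
After deleting one label the error is at most $2E$. The moment bounds give $\langle E^2\rangle\ll o(1)+16^k\,\mathbb EY^{2k}/(2k)!$, which is arbitrarily small for large $k$.

For $c\notin S$ apply (4.1) to the error. For $c\in S$ use
$$\sum_{c\in S}\operatorname*{avg}_{Q\ni c}E=p\,\langle|Q\cap S|\,E\rangle\ll p\langle E^2\rangle^{1/2}.$$
Thus the samples determine $U_a$ to within $\kappa/2$ outside $\kappa p/2$ labels. ∎

## 5. Propagation of matchings

We compare two polynomials $P,P'$ with the same $N$ and $p$. For $R\ge1$ put $|(s,u)|_R=R|s|+|u|$. For a region $A$, define the pseudometric
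$$d_{A,R}(P,P')=\frac1{pR}\sup\sum_i\big(\phi_i(z_i)-\phi_i(z_i')\big).$$
Here $z_i,z_i'$ are the positions for $P,P'$. The function $\phi_i$ depends only on the label and colour of $i$. It is supported in $A$, bounded by 1, and 1-Lipschitz for $|\cdot|_R$.

A *partner* of a site $i$ of $P$ is a site $i'$ of $P'$ with the same label and colour. Its *displacement* is $w_i=(s_i,u_i)=z'_{i'}-z_i$. If $f$ is supported in $A$, then for every label
$$|U_f(c)-U_f'(c)|\le p^{-1}\sum|a-a'|\ll_f d_{A,1}(P,P').\tag{5.1}$$

### 5.1 Bounded regions

**Proposition 5.1.** *For every sufficiently divisible $q$ there is $T\geq1$ with the following property. Given a square $A$, there is $C$ such that, for small $\epsilon$ and large bad $N$, the function $\mathcal E$ can be chosen as follows. If $d_{[-T,T]^2,1}(P,P')\le\epsilon$, then all but $(\mathcal E(P)+\mathcal E(P'))p$ sites of $P$ in $A$ have a partner with $|w_i|\le C\epsilon$. The site and its partner are the only sites of $P$ and $P'$ with that label within distance 2 of $A$.*

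*Proof.* Use Lemma 3.1 on a large square, with tolerance $\epsilon^2$. We may assume $\mathcal E(P),\mathcal E(P')\le\epsilon^3$, since we can afterwards multiply $\mathcal E$ by a constant depending on $\epsilon$.

*Step 1: the test functions.* Fix an ultrafilter of bad lengths. Apply Lemma 2.2 to $f_0$ and $\kappa=\frac12|\lim g_{f_0}(0,0)|$, obtaining $r$. Choose lattices
$$r^{-1}\mathbb Z^2=K_0\supset K_1\supset\dots\supset K_h=\mathbb Z^2$$
of prime indices. Let $L$ bound the supports of the corresponding functions of Lemma 2.1(ii). Choose $a_0$ coprime to $r$ and so large that $f_0$, stretched horizontally by $a_0$, is supported in $t\le-hL-2$. Put $K=a_0\mathbb Z\times\mathbb Z$, so that
$$r^{-1}K\subset K_0,\qquad r^{-1}K\cap\mathbb Z^2=K.\tag{5.2}$$
We use three families.

* **(F1)** The test functions that represent $\Phi_{f_0}(k(P+bn/N^2))$ for $k\le k_0$ and $b=0,1$, stretched horizontally by $a_0$. Their supports lie in a compact set independent of $k_0$. We add a second copy of the family, sheared so that the two compact sets are disjoint.
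* **(F2)** The functions of Lemma 2.1(ii) for $K_l\subset K_{l-1}$, with all their translates by $K_{l-1}$ in the second variable. As the index is prime, their conditional means distinguish $0$ from every other class of $K_{l-1}/K_l$.
* **(F3)** The pair $f_1,f_2$.

Choose $\theta$ small in terms of $a_0$, the shear, (F2) and (F3). Then choose $k_0$.

Only finitely many strict inequalities from Lemma 2.1 are involved, and they hold on a set in the ultrafilter. By compactness of the space of ultrafilters, finitely many such choices cover all large bad $N$.

For sufficiently divisible $q$, the rescaling that takes $K$ to $q\mathbb Z^2$ takes every lattice in use into $\mathbb Z^2$. We apply it, but keep the original coordinates in the notation. It does not change the expected number of points in any support.

*Step 2: recognising a partner.* Let $i$ be a site of $P$ whose label $c$ is regular for both polynomials. Centre the test functions at $i$. By (2.2), the votes of $P$ at $c$ are $G_f(0,0)+O(\epsilon^2)$. Say that votes *agree* if those of $P'$ differ from these by less than a small constant.

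Suppose that the votes for (F1) agree. At most one nearby site of $P'$ has label $c$, so $U'_f(c)=V_f'(c)$ for one of the two copies. Regularity and Lemma 2.2 then give a site $i'$ of $P'$ with label $c$, at distance $O(\theta)$ from $i$. Its colour is congruent to that of $i$ modulo $r^{-1}K$.

If the colours are congruent modulo $K_{l-1}$ and the votes for the $l$-th part of (F2) agree, then they are congruent modulo $K_l$. After $h$ such steps they are equal, by (5.2). If, finally, the votes for (F3) differ by $\epsilon'$, then the invertible Jacobian gives $|w_i|\ll\epsilon'+\epsilon^2$.

*Step 3: a small advance.* Let $\kappa_0<1$ be such that (F3) is supported in $t\le-2\kappa_0$. Suppose that the distance is $O(\epsilon)$ on $[-H,-\kappa_0]\times[-H,H]$, with $H$ large. Away from the boundary, all but $O(\sqrt\epsilon\,p)$ sites there have a partner within $\sqrt\epsilon$.

By (5.1), the votes for (F1) agree at centres with $t\le hL+1$ that are well inside the other three sides. So sites there are matched within $O(\theta)$, with colours congruent modulo $K_0$.

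Suppose that colours are congruent modulo $K_{l-1}$ up to $t=(h-l+1)L+1$. The $l$-th part of (F2) needs congruence modulo $K_l$ only at a fixed positive distance to the left of its centre. Where this is known, its votes differ by $O(\theta+\sqrt\epsilon)$, so they agree. Moving to the right in boundedly many steps gives congruence modulo $K_l$ up to $t=(h-l)L+1$. Each step costs a bounded amount of height, and only irregular labels are lost.

Hence the sites with regular labels and $|z_i|\le\kappa_0$ have partners. By (5.1) for (F3), their displacements are $O(\epsilon)$. The same holds with $P$ and $P'$ exchanged.

*Step 4: iteration.* After a shear, the rectangle of Step 3 lies in the open quadrant $t<0$, $y<0$. By reflection we can use any quadrant. For large $T$, closeness on $[-T,T]^2$ therefore gives a matching, and so closeness $O(\epsilon)$, on a square that is larger by a fixed amount. Iterate. ∎

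Put $w_i=0$ at exceptional sites. Let $f=(f_1,f_2)$ be the plain pair of Lemma 2.1(i), or a fixed sheared, reflected or rescaled copy that is admissible in Lemma 3.1. Let $\mathsf J$ be its Jacobian matrix. Centre $f$ at a non-exceptional site $i$. Then $U_f'(c_i)-U_f(c_i)=\mathsf Jw_i+O(\epsilon^2)$.

We can also expand (3.1) to first order in $a'-a$. Since three values of $Q$ are independent, the remainder is at most $(p^{-1}\sum|a'-a|)^2$. When $\mathcal E(P),\mathcal E(P')\le\epsilon^2$, this gives
$$w_i=\frac1p\sum_jk_{ij}w_j+O(\epsilon^2),\qquad k_{ij}=\mathsf J^{-1}\operatorname*{avg}_{Q\ni c_i,c_j}\frac{\partial\Phi_f(P_Q)}{\partial z_j}.\tag{5.3}$$
Here $k_{ij}=0$ if no $Q$ contains both labels. The matrices $k_{ij}$ are bounded and depend on $P$ only. They vanish unless $z_j-z_i\in\operatorname{supp}f$.

### 5.2 Tall regions

For $R\ge20T$ put $A_R=[-20T,20T]\times[-R,R]$ and $\rho_R=d_{A_R,R}$. Let $\mathcal E^*$ be $\mathcal E$ plus the supremum, over $R\ge1$, of its averages over the shears $X(t)=a+bt$ with $|a|,|b|\le R$. Call $P$ *typical* if $\mathcal E^*(P)\le\epsilon^5$. Wiener's maximal inequality gives $\mathbb P(\mathcal E^*>s)\ll\omega/s$. Hence
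$$\mathbb P(P\text{ is not typical})+\mathbb E\min(1,\mathcal E^*)=o(1/\log\log N_*).\tag{5.4}$$
A typical $P$ has $O_L(pR)$ sites in $LA_R$.

We shall use the next two lemmata for boundedly many $L$ and boundedly many multiples of $\epsilon$. One function $\mathcal E$ is chosen to serve them all. The constants $C$ do not depend on $\epsilon$ or $R$.

**Lemma 5.2.** *For each $L$ there is $C$ such that the following holds for small $\epsilon$ and large bad $N$. Suppose that $P,P'$ are typical and $d_{A_R\cap\{|t|\ge T\},R}(P,P')\le\epsilon$. Then all but $C(\mathcal E^*(P)+\mathcal E^*(P'))pR$ sites in $LA_R$ have a partner with $|w_i|_R\le C\epsilon$. No other site with that label lies within $|\cdot|_R$-distance $1/C$ of them.*

*Proof.* It suffices to reach heights $|y|\le4R$ and then iterate. Let $i$ be a site with, say, $t_i\ge0$. Take a point within vertical distance 1 of $z_i$. Consider the lines through it that meet $\{t=-19T,\ |y|\le R/4\}$. Their slopes fill an interval $B$ of length $\asymp R$.

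Shear such a line to the horizontal axis. The square of half-side $T$ about $(-19T,0)$ then corresponds to a parallelogram in $A_R$. Any point of the plane lies in these parallelograms for a set of slopes of bounded length. So the integral over $B$ of admissible functions $\phi_i$ for these squares is $O(1)$ times an admissible function for $A_R\cap\{|t|\geq T\}$. The distance on the square therefore has average $O(\epsilon)$, and is $O(\epsilon)$ for 99% of the slopes.

Apply Proposition 5.1 to these lines, and integrate its exceptional sets over all lines. Outside the stated number of sites, we can choose the point so that 90% of the slopes $b\in B$ are *good*. This means that exactly one site of $P'$ with label $c_i$ has displacement satisfying $|s|+|u-bs|\le1$, and that it is a partner with $|s|+|u-bs|\le C\epsilon$.

Each partner that arises gives an interval $I=\{b:|u-bs|\le C\epsilon\}$. No slope in the concentric dilate $100I$ outside $I$ is good. Suppose that all these intervals are shorter than $|B|/200$. Then every good slope lies in a subinterval of $B$ in which 90% of the slopes are not good. Taking a subcover of overlap at most two, we find that the good slopes have measure at most $\frac29|B|$, a contradiction.

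So some $I$ has length $\gg R$, and its partner has $|w_i|_R\ll\epsilon$. Uniqueness follows from uniqueness at a good slope in $I$. ∎

**Lemma 5.3.** *For each $L$ there is $C$ such that, for small $\epsilon$ and large bad $N$, every set of typical polynomials of $\rho_R$-diameter at most $L\epsilon$ is a union of $C$ sets of $\rho_{2R}$-diameter at most $\epsilon/10$.*

*Proof.* Fix $P$ in the set and match every other member to it by Lemma 5.2. For $i\in3A_R$, apply (5.3) after shearing the lines of slope $|b|\le R$ near $z_i$ to the horizontal. This expresses $u_i-bs_i$ in terms of the other displacements. Averaging against $1$ and $b/R$ recovers $u_i$ and $Rs_i$.

A given site $j$ contributes only for a set of slopes of bounded length, because $f$ vanishes near $t=0$. Hence the vector $\mathbf w=(Rs_j,u_j)_j$ satisfies
$$\mathbf w_i=(\mathsf K\mathbf w)_i+\text{error}_i,\qquad \frac1{pR}\sum_i|\text{error}_i|\ll\epsilon^2.$$
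Exceptional sites and lines are absorbed in the error, by typicality and Lemma 3.1(a).

The matrix $\mathsf K$ depends only on $P$. It has size $O(pR)$ and entries $O(1/(pR))$, so its Hilbert–Schmidt norm is bounded. For any $\kappa>0$, the vectors $\mathsf K\mathbf w$ therefore lie in $O_\kappa(1)$ balls of radius $\kappa\epsilon$ in the normalised $\ell^2$ norm. Two polynomials from one ball are at $\rho_{2R}$-distance $O(\kappa\epsilon+\epsilon^2)$. ∎

## 6. Infinitesimal symmetries

Let $\mu$ be a limit law along bad lengths, and write $\Pi(\phi)=\sum_{z\in\Pi}\phi(z)$. Let $\mathfrak g$ be the space of continuous vector fields $Z$ on the plane such that
$$\mathbb E_\mu\big[\Pi(Z\phi)\,e^{-\Pi(\phi)}\big]=0\qquad\text{for all }0\le\phi\in C_c^\infty.\tag{6.1}$$

**Lemma 6.1.** *Every $Z\in\mathfrak g$ has the form $Z(t,y)=\big(\sigma(t),\,\varphi(t)-\sigma'(t)y\big)$ with $\sigma,\varphi$ analytic.*

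*Proof.* Differentiating (6.1) in a direction $\psi\geq0$ gives
$$\mathbb E[\Pi(Z\psi)e^{-\Pi(\phi)}]=\mathbb E[\Pi(Z\phi)\Pi(\psi)e^{-\Pi(\phi)}].$$
For $\phi=0$ this says that $Z$ is divergence free. Now take $e^{-\phi}=1-f$ with $f\in\{f_1,f_2\}$, and let $\psi$ be supported near $0$. The left side is $-\int\psi\,Z(\lim\Gamma_f)$. The right side is at most $\int\psi\int|Z\phi|$ in absolute value. By Lemma 2.1(i),
$$|Z(0)|\ll\int_{\operatorname{supp}f_1\cup\operatorname{supp}f_2}|Z|.$$

The same holds at every point, with the support placed in any open quadrant. So on a large square the supremum of $|Z|$ is bounded by a constant times its $L^2$ norm. Also, a field that vanishes on this square vanishes everywhere. Hence $\mathfrak g$ is finite dimensional.

Being translation invariant, $\mathfrak g$ consists of exponential polynomials. Its finitely many exponents are permuted by linear shears, so its elements are polynomial in $y$.

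Write $Z=(H_y,-H_t)$, and let $V=\{\varphi:(0,\varphi(t))\in\mathfrak g\}$. Then $V$ contains $1,t,t^2$. For $\varphi\in V$, integrating (6.1) shows that the maps $y\mapsto y+\tau\varphi(t)$ preserve $\mu$, and hence $\mathfrak g$.

Suppose that $H$ has degree at least 2 in $y$. Differentiating in $y$, we may assume that its top term is $h(t)y^2$. The coefficient of $\tau^2$ in $H(t,y+\tau\varphi)$ shows that $(h\varphi^2)'\in V$. By polarisation, $(h\varphi_1\varphi_2)'\in V$ for all $\varphi_1,\varphi_2\in V$.

Counting orders of vanishing at a point shows that these products span a space of dimension at least $2\dim V-1$. Thus $\dim V\ge2\dim V-2$, which contradicts $\dim V\ge3$. ∎

Write $P^x$ for the shear of $P$ by $X(t)=xt^2$.

**Proposition 6.2.** *If $q$ is sufficiently divisible, there is $L$ with the following property. Let $20T\le R\le|x|$ and $\eta>0$. For small $\epsilon$ and large bad $N$ there is an event of probability at least $1-\eta$ on which, for polynomials with the same $p$,*
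$$\rho_R(P,P')\le\epsilon\ \text{ and }\ \rho_R(P^x,P'^x)\le\epsilon\quad\Longrightarrow\quad\rho_{|x|}(P,P')\le L\epsilon.$$

*Proof.* Suppose not. Take a sequence $\epsilon\to0$ and lengths at which the statement fails, and take limits along an ultrafilter. We may let $N$ grow so fast that Sections 3 and 5 apply, with probability $1-o(1)$, to countably many squares and test functions.

Below we impose countably many further conditions. They hold either with probability $1-o(1)$ or with arbitrarily small failure probability. So all can be imposed on events of probability $1-\eta$. Pick a violating pair $P,P'$ in each such event. By Proposition 5.1, $w_i/\epsilon$ is bounded on every square.

*Step 1: the kernel in (5.3).* Let $\Xi(P;v,v')$ be a bounded function of $P$ and two of its points, periodic and $N^{O(1)}$-Lipschitz. The polynomials $P_Q$ through two sites $i,j$ form a coset of the subgroup of order $p$ in the circle
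$$P_Q+s(n-n_i)(n-n_j),\qquad s\in\mathbb R/q\mathbb Z.$$
A sum over pairs of sites, divided by $p^2$, is the average over $Q$ of a sum over pairs of points of $P_Q$. The law of $P_Q$ is invariant under rotation of these circles. Expanding in $s$ as in Lemma 3.1, we find that for all but $o(p^2)$ pairs the average of $\Xi$ over $Q\ni c_i,c_j$ is its circle mean plus $o(1)$.

In particular, for almost all pairs,
$$k_{ij}=k(v_j-v_i,\,y_j-y_i)+o(1),$$
where $v_i,v_j\in\mathbb Z^2$ index the two points of $P_Q$. The kernel $k(n,m,y)$ is deterministic and bounded. It is supported where $|n|\asymp N$ and $|y|\ll1$. Linear shears show that it is Lipschitz in $y$ and has period $n$ in $m$.

Iterate (5.3) once. Up to negligible terms, the new kernel $p^{-1}\sum_jk_{ij}k_{jl}$ is the average over $Q\ni c_i,c_l$ of a sum over the points of $P_Q$. By Lemma A.2 this sum can be truncated with arbitrarily small error, so its average is again a circle mean. On the circle, the value of the polynomial at any third integer is uniform. Therefore
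$$w_i=\frac1p\sum_l(k*k)(v_l-v_i,\,y_l-y_i)\,w_l+o(\epsilon)\tag{6.2}$$
on average over $i$. The convolution uses $N^{-1}\sum_n$, the mean over $m$, and $dy$.

*Step 2: Fourier expansion.* Expand $k$ in characters of $(n,m,y)$ on a box containing the support of $k*k$. The coefficients of $k*k$ are proportional to the squares of those of $k$. Discarding the coefficients of $k$ below $\kappa$ therefore changes $k*k$ by $O(\kappa)$ in $L^2$.

Only $O(\kappa^{-2})$ coefficients remain. Their $y$-frequencies are bounded. Their $m$-frequencies are rational with bounded denominator, since a denominator $d$ occurs only where $d\mid n$. So $k*k$ is a limit in $L^2$ of finite sums of terms $e(\theta\cdot v)\,\mathsf k_\theta(n/N,y)$.

Here $\theta$ runs through sequences $(\theta_{1,N},\theta_2)\in\mathbb R/\mathbb Z\times\mathbb Q/\mathbb Z$. We identify two sequences if they differ by $(O(1/N),0)$, and fix representatives. The limiting coefficients satisfy $\sum_\theta\|\mathsf k_\theta\|_2^2\ll1$.

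Interpret $e(\theta\cdot v_i)$ through $(n,m/p)$, with $m/p$ reduced modulo the denominator of $\theta_2$. Pairs of sites are uniformly distributed in expectation, so the approximations persist in (6.2) by Markov's inequality. By pairwise independence, $p^{-1}\sum e(\theta\cdot v_i)\delta_{z_i}$ tends to Lebesgue measure for $\theta=0$ and to zero otherwise. We impose this for the countably many $\theta$ that occur.

Let $Z_\theta$ be the density of the weak limit of $(p\epsilon)^{-1}\sum e(\theta\cdot v_i)w_i\delta_{z_i}$. Then (6.2) gives, in mean square,
$$w_i/\epsilon\sim\sum_\theta e(-\theta\cdot v_i)Z_\theta(z_i),\qquad Z_\theta(z)=\int\mathsf k_\theta(z')Z_\theta(z+z')\,dz'.$$

*Step 3: only torsion frequencies occur.* Use copies of $f$ supported in each of the four quadrants. If all four kernels have $\|\mathsf k_\theta\|_1\le\frac12$, the supremum of $|Z_\theta|$ on a large square is at most half of itself. Thus $Z_\theta=0$ outside a set $\Theta$ of at most $D_0$ frequencies.

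The number $D_0$ depends only on the finitely many pairs $(f_1,f_2)$. We may therefore require $(D_0+1)!\mid q$.

For $a\le D_0+1$, repeat the argument on each coset of $a\mathbb Z^2$ with the rescaled pair. In the coordinates of the coset the kernels are unchanged, and $\theta$ becomes $a\theta$. So $Z_\theta\ne0$ implies $a\theta\in\Theta$ for all $a\le D_0+1$. Hence $\theta$ has order at most $D_0$, and $q\theta=0$. On each colour class we conclude that
$$w_i=\epsilon Z(z_i)+o(\epsilon)$$
on average, for a continuous field $Z$ that may depend on the colour.

*Step 4: conclusion.* Let $f$ be supported on one colour. By Lemma 3.1(b), the averages of $\Phi_f(P_Q)$ and $\Phi_f(P'_Q)$ differ by $O(\epsilon^2)$. Expand the difference to first order and divide by $\epsilon$.

As $Q$ varies, the empirical law of the points of this colour tends to $\mu$ dilated by $q$. Its second moments are bounded, by Lemma 3.1(a). We obtain (6.1) for this dilate. So $Z=(\sigma,\varphi-\sigma'y)$, by Lemma 6.1.

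By Lemma 5.2, the first hypothesis gives $|\varphi|\le C$ on $|t|\le20T$. After the shear, the vertical displacement on the axis $y=0$ is $\varphi+x(t^2\sigma)'$. The second hypothesis bounds this by $C$ as well. Thus $|(t^2\sigma)'|\le2C/|x|$. Integrating from $0$ gives $|\sigma|+|\sigma'|\ll1/|x|$ on $T/2\le|t|\le20T$.

Hence $|Z|_{|x|}\ll1$ on $A_{|x|}\cap\{|t|\ge T/2\}$, with a constant independent of $R$ and $x$. Lemma 5.2 now gives $\rho_{|x|}(P,P')\le L\epsilon$, a contradiction. ∎

## 7. Proof of the main theorems

### 7.1 Partitions and information

Fix $q$ and $T$. For each bad $N$, each $p$ and each $R$, choose typical *centres* that are $\epsilon/4$-separated for $\rho_R$. Select them greedily, in increasing order of $\lfloor\mathcal E^*/\omega\rfloor$. Every typical $P$ is then within $\epsilon/4$ of a centre $P_0$ with $\mathcal E^*(P_0)\le\mathcal E^*(P)+\omega$. Assign $P$ to such a centre, and put all atypical polynomials in one further cell. Call this partition $\mathcal P_{N,R}$.

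Since $\rho_R\le2\rho_{2R}$, Lemma 5.3 gives the following fact.

> **(∗)** A set of typical polynomials of $\rho_R$-diameter $O(\epsilon)$ meets $O(1)$ cells of $\mathcal P_{N,R}$ and of $\mathcal P_{N,2R}$.

For fixed $R$ and small $\epsilon$ we also have
$$\log|\mathcal P_{N,R}|=o(\log N_*).\tag{7.1}$$
To see this, apply Lemma 4.1 with small $\kappa$ to (F1)–(F3), centred at a fine net in $2A_R$. We let $\mathcal E$ cover these functions too. By Step 2 of Proposition 5.1, two typical polynomials in the same classes have $\rho_R\ll_R\epsilon^2$. So they cannot both be centres. Finally, $p(\log p)^{-1-\kappa_1}=o(\log N_*)$.

For a partition $\mathcal A$ let $I(\mathcal A)(P)=-\log\mathbb P(\mathcal A(P)\mid p)$, where $\mathcal A(P)$ is the cell of $P$. We use two standard consequences of Markov's inequality. Each holds outside probability $e^{-\lambda}$.

* **(I1)** If, within an event, each cell of $\mathcal A$ meets at most $M$ cells of $\mathcal B$, then $I(\mathcal A\vee\mathcal B)\le I(\mathcal A)+\log M+\lambda$ on that event.
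* **(I2)** $I(\mathcal C)+I(\mathcal A\vee\mathcal B\vee\mathcal C)\le I(\mathcal A\vee\mathcal C)+I(\mathcal B\vee\mathcal C)+\lambda$.

Passing from $N$ to $N/K$ keeps labels and colours, and maps positions by $(t,y)\mapsto(Kt,y/K)$. The new rectangle $A_R$ is therefore a vertical strip of relative width $1/K$ in the old $A_{KR}$. The new norm $|\cdot|_R$ is at most the old norm $|\cdot|_{KR}$.

### 7.2 Long and short steps

**Lemma 7.1.** *There is $D$, independent of $\epsilon$ and $R$, with the following property. Let $K\geq2$ be a power of 2, and let $N$ and $N/K$ be bad. Then, outside probability $2K^{-1}+o(1/\log\log N_*)$,*
$$\max\big\{I(\mathcal P_{N,KR}),\,I(\mathcal P_{N/K,R})\big\}\le I(\mathcal P_{N,R})+D\log K.$$

*Proof.* The first bound follows from (I1) by iterating (∗).

For the second, match $P$ to its centre $P_0$ in $\mathcal P_{N,KR}$ by Lemma 5.2. Translate both by a random integer $h\in[1,N]$. The expected number of exceptional sites in the narrow strip is $O((\mathcal E^*(P)+\omega)pR)$. By (5.4) we can fix $h$ so that, outside probability $o(1/\log\log N_*)$, the following holds. The polynomial $P(\cdot+h)$ is typical at both lengths. At length $N/K$ it is within $\rho_R$-distance $O(\epsilon)$ of $P_0(\cdot+h)$.

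By Lemma 5.2 and (∗), the cell of $P(\cdot+h)$ in $\mathcal P_{N,R}$ leaves $O(1)$ choices for the cell of $P$. This leaves $K^{O(1)}$ choices for $P_0$. Each of these leaves $O(1)$ choices for the cell of $P(\cdot+h)$ in $\mathcal P_{N/K,R}$. Apply (I1), noting that $P(\cdot+h)$ has the law of $P$. ∎

Choose constants in the following order: an integer $k_*\ge8D$; a small $\eta>0$; a small $\delta\in2^{-\mathbb N}$; a small $\epsilon$. Then let $N_*\to\infty$. Put $R_k=20T\delta^{-k}$. For indices $j$ such that $\delta^jN_*$ is bad, define
$$I_j(k)=\frac{I(\mathcal P_{\delta^jN_*,R_k})}{\log(1/\delta)}.$$
Let $\Delta_j(k)$ be $I_j(k+1)-I_j(k)$ truncated to $[0,D]$.

Write $\lesssim$ for an inequality that holds up to an additive $O(\eta)$, outside probability $O(\eta)$. By Lemmata 5.2 and 7.1, (∗) and (I1), the truncation is negligible in this sense.

**Lemma 7.2.** *If $\delta^jN_*$ and $\delta^{j+1}N_*$ are bad and $k<k_*$, then, with $x=R_{k+3}$,*
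$$I_{j+1}(k)-I_j(k)\ \lesssim\ \Delta_j(k)-\tfrac12\big[\Delta_j(k+1)+\Delta_j(k+2)\big](P^x)-\tfrac32.$$

*Proof.* Put $N=\delta^jN_*$, $\mathcal A=\mathcal P_{N,R_{k+1}}$ and $\mathcal C=\mathcal P_{\delta N,R_k}$. Let $\mathcal B$ be the partition according to the $\mathcal A$-cell of $P^x$.

By Lemma 5.2, two typical polynomials in one $\mathcal A$-cell are $O(\epsilon)$-close at length $\delta N$. The same holds for a $\mathcal B$-cell. Indeed, on $|t|\ll\delta$ the shear moves heights by $O(R_{k+1})$. It changes vertical displacements by $O(x\delta\epsilon/R_{k+1})=O(\epsilon/\delta)$, which is $O(\epsilon)$ in the new coordinates. So (∗) and (I1) give
$$I(\mathcal A\vee\mathcal C)\le I(\mathcal A)+O(\log\eta^{-1})$$
outside probability $O(\eta)$, and likewise for $\mathcal B$.

By Proposition 6.2 with the shear $-x$, the cell in $\mathcal A\vee\mathcal B$ leaves $O(1)$ choices for the cell of $P^x$ in $\mathcal P_{N,R_{k+3}}$. Now (I2) gives
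$$I_{j+1}(k)\lesssim I_j(k+1)-\big[I_j(k+3)-I_j(k+1)\big](P^x).\tag{7.2}$$

Next consider the shears $P^{lL\epsilon}$ for $1\le l\le\delta^{-3}$, where $L$ is a large constant. Keep those that are typical at both lengths. They are $O(\epsilon)$-close at length $\delta N$, so they lie in $O(1)$ cells of $\mathcal C$.

They lie in distinct cells of $\mathcal A$. Indeed, between any two of them each site with $|t|\ge1$ moves by a small amount that is at least $L\epsilon$. This is incompatible with the uniqueness in Lemma 5.2.

Within one cell of $\mathcal C$, at most $\eta\delta^{-3}$ cells of $\mathcal A$ have conditional probability above $\delta^3/\eta$. Averaging over $l$ shows that $P$ lies in such a cell with probability $O(\eta)$. Hence
$$I_{j+1}(k)\lesssim I_j(k+1)-3.\tag{7.3}$$
Take the mean of (7.2) and (7.3). ∎

### 7.3 Proof of Theorem 1.3

Let $J=\lfloor\vartheta\log N_*/(2\log\delta^{-1})\rfloor$. Suppose that $\delta^jN_*$ is bad for all but $\eta J$ indices $j\le J$. List the bad indices as $j_0<\dots<j_m$, and fix $k<k_*$.

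If $j$ and $j+1$ are both bad, let $\xi_j(k)$ be the upper bound in Lemma 7.2 when that bound holds, and $D$ otherwise. Then $|\xi_j(k)|\le D+2$. Since $P^x$ has the law of $P$, the terms $\mathbb E\Delta_j$ telescope in $k$:
$$\frac1{k_*}\sum_{k<k_*}\mathbb E\,\xi_j(k)\le\frac{2D}{k_*}-\frac32+O(D\eta)\le-1.\tag{7.4}$$

Bisect the list of steps $j_l\to j_{l+1}$ repeatedly. This gives a binary tree of blocks, of depth $O(\log\log N_*)$. A block from $j$ to $j'$ has length $j'-j$. Say that it *fails* if $I_{j'}(k)>I_j(k)+D(j'-j)$.

Let $W$ be the total length of the parents of failing blocks, plus the total length of the steps that are longer than 1. By Lemma 7.1, a block of length $g$ fails with probability at most $2\delta^g+o(1/\log\log N_*)$. Summing over the levels of the tree gives
$$\mathbb EW\le\big(O(\delta)+o(1)+2\eta\big)J.$$

The root fails with probability $o(1)$. Suppose that it does not fail. Then the maximal parents of failing blocks do not fail, and neither do the single steps outside them. Adding along these blocks, we obtain
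$$-I_{j_0}(k)\le I_{j_m}(k)-I_{j_0}(k)\le\sum_j\xi_j(k)+(2D+2)W.$$
Take expectations on this event and average over $k$. By (7.1) the left side is $-o(J)$. By (7.4) the right side is at most $-J+O(D\eta J)$. This is a contradiction for small $\eta$.

So at least $\eta J$ of the lengths $\delta^jN_*$ are not bad. Apply this with $uN_*$ in place of $N_*$, and integrate $du/u$ over $\delta\le u\le1$. ∎

### 7.4 Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Let $\mathcal U$ shrink and $\vartheta$ tend to zero slowly. Theorem 1.3 gives lengths $N_j$ with $\log N_{j+1}\sim\log N_j$ along which $\Pi_{N_j}$ tends to the Poisson process. We may round them to integers.

Fix $(\alpha,\beta)$ and let $\gamma$ be uniform. The numbers $N_j(P(n)-m)$, with $1\le n\le N_j$ and $m\in\mathbb Z$, form a stationary point process on $\mathbb R$. The average of these laws over $(\alpha,\beta)\in[0,1]^2$ tends to the Poisson law. That law is ergodic, so it is extreme among stationary laws. Hence the laws themselves converge to it in probability.

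In particular, the probability $\int_s^\infty F_{N_j}(s';P)\,ds'$ that an interval of length $s$ is empty tends to $e^{-s}$. By monotonicity, $\mathcal D_{N_j}\to0$ in probability. This property passes to every absolutely continuous law, and gives almost sure convergence along a subsequence. ∎

*Proof of Theorem 1.2.* Let $N=N(X)$ be the largest $N_j\le X^{2/3}/\log X$. It suffices to treat one law $\lambda$ of $x$ with positive density. We choose it with $\hat\lambda$ supported in $(-\frac12,\frac12)$.

Let $\nu$ be the law on $(\mathbb R/\mathbb Z)^2$ of the coefficients $(x/2,(M+c)x+\alpha)$ of $P(M+\cdot)$. Then
$$|\hat\nu(k,l)|\le\mathbb E_M\big|\hat\lambda\big(k/2+l(M+c)\big)\big|.$$
This vanishes for $l=0\neq k$. For $l\ne0$ at most one $M$ contributes, so it is $O(1/X)$. It is nonzero for only $O(K)$ pairs with $|k|\le K$.

Take $K=\lfloor N^3\log N\rfloor$, and convolve $\nu$ with the Fejér kernel of degree $K$. The resulting density differs from 1 by $O(\sqrt K/X)=o(1)$ in $L^2$. So Theorem 1.1 applies to the smoothed coefficients. With probability $1-o(1)$, the smoothing moves each of the $N$ points by $o(1/N)$, and this does not affect the limit. ∎

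### 7.5 Final discussion

The degree is used in two ways. First, the frequencies $h(1,n,n^2)$ satisfy a quadratic equation, which a prime of size about $\log N$ can test. Second, Lemma 6.1 needs $\dim V\ge3$. Both fail for linear polynomials, whose limit process is a random lattice. The restriction to a sequence of lengths comes from (7.1): a long run of bad lengths is needed to exhaust the initial information.

## Appendix A. Two fourth moment bounds

Four values of $P$ are not independent. The following bounds take the place of that property.

**Lemma A.1.** *For $n\in\mathbb Q$, let $g_n$ be a real function of $P(n)$ with mean zero. Suppose that each $g_n$ is a trigonometric polynomial of degree at most $M\geq2$ on $(\mathbb R/q\mathbb Z)^3$. If $|g_n|\le\tau$ and $\sum\mathbb Eg_n^2\le\sigma$, then*
$$\mathbb E\Big(\sum_ng_n\Big)^4\ll(\sigma^2+\tau^2\sigma)\log M.$$

*Proof.* The frequencies have the form $h(1,n,n^2)$. Project first onto those with $h\equiv3^j\pmod{3^{j+1}}$, for one $j$. This preserves the bound $\tau$. Call the resulting sum $S$, and keep the notation $g_n,\sigma$ for its terms and variance.

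For a 3-adic ball $B$ let $S_B=\sum_{n\in B}g_n$. Let $D_B=\sum S_{B'}\overline{S_{B''}}$, summed over distinct maximal proper sub-balls $B',B''$ of $B$. Then
$$|S|^2=\sum_n|g_n|^2+\sum_BD_B.$$

A frequency of $D_B$ determines the polynomial $h(X-n)^2-h'(X-n')^2$. Its discriminant $4hh'(n-n')^2$ is nonzero and determines the radius of $B$. Write $h'/h=r^2$ with $r\equiv1\pmod3$ in $\mathbb Z_3$. The polynomial has exactly one root in $B$, namely $(n+rn')/(1+r)$. This root, and the derivative $2hr(n'-n)$ there, determine the sub-balls containing $n$ and $n'$.

Three facts follow. Each frequency occurs in at most two of the $D_B$, and these balls have equal radius. No such frequency occurs in any $|g_n|^2$. The six products in one $D_B$ are orthogonal.

Let $x_\rho$ be the sum of $\|D_B\|_2^2$ over balls of radius $\rho$. In the identity $\|D_B\|_2^2=\sum\mathbb E|S_{B'}|^2|S_{B''}|^2$, expand both squares as above. Pairwise independence and the overlap bound give
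$$\sum_{\rho'\le\rho}x_{\rho'}\le\sigma^2+\sum_{\substack{B_1\ne B_2\\ \text{radii}<\rho}}|\langle D_{B_1},D_{B_2}\rangle|\le\sigma^2+\sum_{\rho'<\rho}x_{\rho'}.$$
Hence $x_\rho\le\sigma^2$. Only $O(\log M)$ radii occur, so $\|S\|_4^4\ll\sigma^2\log M+\tau^2\sigma$.

Now let $S_j$ be the projection for the index $j$, with variance $\sigma_j$. The functions $2\operatorname{Re}S_j$ are $O(\log M)$ reverse martingale differences, for the σ-algebras of functions of period $q3^{-j}$ in $\gamma$. Their sum is the original sum. Burkholder's inequality gives
$$\Big\|\sum g_n\Big\|_4^2\ll\sum_j\|S_j\|_4^2\ll\sum_j\big(\sigma_j\sqrt{\log M}+\tau\sqrt{\sigma_j}\big)\ll(\sigma+\tau\sqrt\sigma)\sqrt{\log M}.\qquad∎$$

The second bound is of the kind established in [12]. We include a proof.

**Lemma A.2.** *The number of points of $\Pi_N$ in a fixed square has bounded fourth moment.*

*Proof.* Majorise the count using a Fejér kernel. It suffices to show that the system $\sum_{i=1}^4h_i(1,n_i,n_i^2)=0$ has $O(N^4)$ solutions with distinct $n_i=O(N)$ and $0<|h|\le N$.

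The $h_i$ are proportional to $1/\prod_{j\ne i}(n_i-n_j)$. So they sum to zero, and their product is a nonzero square. There are $O(K^{2+\varepsilon})$ such vectors with $|h|\le K$. Indeed, after a permutation $h_1+h_2\ne0$. Given $h_1,h_2$, let $d$ be the squarefree part of $h_1h_2$. The equation $(h_3-h_4)^2+4dZ^2=(h_1+h_2)^2$ has $O(K^\varepsilon)$ relevant solutions, by the divisor bound.

A primitive $h$ determines the primitive direction $s$ of $(n_i-n_4)_i$ up to $O(1)$ choices, and $|h|\ll|s|^3$. The number of solutions is therefore
$$\ll\sum_{h\text{ primitive}}N\cdot\frac N{|s|}\cdot\frac N{|h|}\ll N^3\sum_h|h|^{-4/3}\ll N^{11/3+\varepsilon}.\qquad∎$$
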